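\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}\newcommand{\cA}{\mathcal A}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathrm d}\newcommand{\e}{\varepsilon}\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\dG}{\mathrm d\Gamma}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
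\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Large deviations and the failure of screening\\ in the three-dimensional quantum jellium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Wigner's jellium in three dimensions, with point charges, at any density and any positive temperature. We prove a large deviation principle at speed $N^{5/3}$ for the empirical measure of the particles. The rate function is an optimal transport action whose minimizers solve the Euler--Poisson equations. The principle is complete for Bose and Boltzmann statistics. For Fermi statistics we prove the full upper bound, and the matching lower bound at every profile reached by a smooth minimizer. It follows that the electron gas does not screen: a macroscopic bias confined to one region changes the density outside it, with a tail of order $r^{-10}$. By a separate algebraic argument, we show that no stationary state that is invariant under translations and time reversal has exponentially clustering reduced density matrices.
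\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Wigner's jellium \cite{Wig} consists of electrons that repel each other through the Coulomb potential and move in a uniform background of opposite charge. It is the reference model for the electrons in a metal. In three dimensions its free energy has a thermodynamic limit \cite{LN}, but few theorems describe the positions of the electrons.

For the classical Coulomb gas, large deviations are understood on two scales. Macroscopic changes of the density have a cost given by their Coulomb energy \cite{JLM,CGZ}, and microscopic changes obey the process-level principle of Lebl\'e and Serfaty \cite{LS}. Hirsch, Jansen and Jung \cite{HJJ} carried the latter over to a quantum jellium, as a first step towards a large deviation theory of quantum Coulomb systems. Their system is a wire, with smeared charges and Boltzmann statistics. We know of no large deviation principle (LDP) for the three-dimensional quantum model on either scale.

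Quantum mechanics is expected to change the picture in a basic way. A dilute classical plasma has exponentially decaying correlations, a property known as Debye screening \cite{BF80}. Brydges and Federbush \cite{BF81} suggested that a quantum plasma does not. Brydges and Seiler \cite{BS} ruled out exponential decay for certain observables extended in imaginary time, and Brydges and Keller \cite{BK} found power laws in an approximate model. By formal expansions, Alastuey and Martin \cite{AM} predicted that the charge correlations of the jellium decay like $r^{-10}$. Proving the absence of exponential screening is listed as an open problem in the review \cite[Section I.A]{BM}.

In this work we establish the macroscopic LDP for the three-dimensional quantum jellium, and we show that this model does not screen. The two questions are linked. A quantum system produces a rare density profile by transporting charge in imaginary time, and the fields created by this transport are not screened.

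Section \ref{sec:model} introduces the model, states the results and describes what remains open. Section \ref{sec:top} reduces the LDP to five statements, which are proved in Sections \ref{sec:energy}--\ref{sec:inst} and Appendix \ref{sec:dual}. Section \ref{sec:inst} also derives the $r^{-10}$ tail. Section \ref{sec:clust} treats correlations in infinite volume.

\section{Model definition and main results}\label{sec:model}

\subsection{Gibbs state and empirical measure}
Fix a density $\rho>0$ and an inverse temperature $\beta\in(0,\infty)$. Let $\T=\R^3/\Z^3$, and let $G$ solve $-\Delta G=\delta_0-1$ on $\T$ with $\int G=0$. We place $N$ particles on the torus of side $L=(N/\rho)^{1/3}$, with Hamiltonian
\[
H=-\frac12\sum_{i}\Delta_{x_i}+\sum_{i<j}\frac1L\,G\Big(\frac{x_i-x_j}L\Big).
\]
It acts on antisymmetric functions, possibly with a finite spin multiplicity (Fermi statistics), on symmetric functions (Bose), or on all functions (Boltzmann). Its domain is the Sobolev space $H^2$. Put $Z=\Tr e^{-\beta H}$, and let $\P_N$ be the law of the positions in the Gibbs state $e^{-\beta H}/Z$.

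The \emph{empirical measure} $\mu_N=N^{-1}\sum_i\delta_{x_i/L}$ belongs to the space $\cP$ of probability measures on $\T$, which carries the weak topology. We write
\[
a_N=NL^2=\rho^{-2/3}N^{5/3},\qquad \om=\sqrt\rho,\qquad \tau=\beta/2 .
\]
Here $a_N$ is the speed of the LDP and $\om$ is the plasma frequency. Constants $C$ never depend on $N$.

\subsection{Action}
The Coulomb energy is $\cE(\mu)=\frac12\sum_{k\in2\pi\Z^3\setminus0}|\hat\mu(k)|^2/|k|^2$. A \emph{path} is a continuous curve $(\mu_t)_{t\in[0,\tau]}$ in $\cP$, together with a velocity field $v\in L^2(\mu_t\,\dd t)$ such that $\partial_t\mu+\dv(\mu v)=0$. Define
\[
\cA(\mu,v)=\int_0^\tau\Big(\int|v_t|^2\dd\mu_t+2\om^2\cE(\mu_t)\Big)\dd t,
\qquad
I(\nu)=\inf\{\cA(\mu,v):\ \mu_\tau=\nu\}.
\]
The initial point $\mu_0$ is free. The action is convex and lower semicontinuous in $(\mu,\mu v)$, and paths of bounded action are equicontinuous \cite[Chapter 8]{AGS}. Hence the infimum is attained, and $I$ is convex and lower semicontinuous. For continuous $\vp$, put
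\[
\Lambda(\vp)=\max_{\nu\in\cP}\Big(\int\vp\,\dd\nu-I(\nu)\Big),\qquad
\Lambda_N(\vp)=\frac1{a_N}\log\E_N\Big[e^{a_N\int\vp\,\dd\mu_N}\Big].
\]

\begin{definition}[Instantons]
An \emph{instanton} is a pair $u,\mu\in C^6([0,\tau]\times\T)$, where each $\mu_t$ is a positive probability density, such that
\begin{equation}\label{eq:EP}
\partial_tu+\tfrac12|\nabla u|^2=\om^2G*\mu,\qquad \partial_t\mu+\dv(\mu\nabla u)=0,\qquad u_0=0 .
\end{equation}
We denote by $\cR\subset\cP$ the set of endpoints $\mu_\tau$ of instantons.
\end{definition}

\subsection{Main result: large deviation principle}

\begin{theorem}[LDP for the empirical measure]\label{thm:main}\mbox{}
\begin{enumerate}
\item For all three statistics and every closed $A\subset\cP$,
\[\limsup_{N\to\infty}a_N^{-1}\log\P_N(\mu_N\in A)\le-\inf_AI .\]
\item For Bose and Boltzmann statistics and every open $O\subset\cP$,
\[\liminf_{N\to\infty}a_N^{-1}\log\P_N(\mu_N\in O)\ge-\inf_OI .\]
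\item For Fermi statistics, the bound in {\rm(2)} holds with $\inf_{O\cap\cR}I$ in place of $\inf_OI$. The set $\cR$ contains all probability densities close enough to $1$ in $H^{12}(\T)$, and all smooth positive ones that depend only on the first coordinate.
\item For all three statistics and every instanton,
\[\Lambda_N(2u_\tau)=\Lambda(2u_\tau)+O(N^{-2/3}\log N).\]
\end{enumerate}
\end{theorem}

For the classical gas the rate function is $\beta\om^2\cE$. On planar profiles, quantum mechanics only changes the prefactor.

\begin{corollary}[Planar profiles]\label{cor:planar}
For all three statistics, the first marginal of $\mu_N$ satisfies the full LDP at speed $a_N$, with rate function $\nu\mapsto2\om\tanh(\beta\om/2)\,\cE(\nu\otimes\dd y_2\,\dd y_3)$.
\end{corollary}

\subsection{Failure of screening}
Let $\P_N^\vp$ be the probability measure proportional to $e^{a_N\int\vp\,\dd\mu_N}\,\P_N$. In the classical gas, the bias $\e\vp$ with small $\e$ produces the profile $1-\e\Delta\vp/(\beta\om^2)$. This equals $1$ outside the support of $\vp$, so the bias is perfectly screened.

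\begin{theorem}[Algebraic tail of the density]\label{thm:tail}
Let $\vp\in C^\infty(\T)$ and $h=G*\dv(\Delta\vp\,\nabla\vp)$. For all three statistics and all small $|\e|$, the measure $\mu_N$ converges in $\P_N^{\e\vp}$-probability to a deterministic density $\mu^\e$. Uniformly on $\T\setminus\supp\vp$,
\[
\mu^\e=1-c\,\e^4\sum_{a,b}(\partial_a\partial_bh)^2+O(\e^5),
\]
where
\[
c=\frac1{144\,\om^3\sinh^5\om\tau}\int_0^\tau\sinh^2\om t\,(\cosh\om\tau-\cosh\om t)^2\cosh\om t\,\dd t>0 .
\]
\end{theorem}

Outside $\supp\vp$ we have $h=\sum_{a,b}\partial_a\partial_bG*(\partial_a\vp\,\partial_b\vp)$ up to a constant, which is a quadrupole potential. Suppose that $\vp$ is a fixed shape rescaled to a small diameter $\ell$, and that $\int\nabla\vp\otimes\nabla\vp$ is not a multiple of the identity. At distances $\ell\ll r\ll1$ from the support, $\nabla^2h$ is then of order $r^{-5}$. The coefficient of $\e^4$ thus decays like $r^{-10}$, the power found in \cite{AM} for the charge correlations.

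Our last result concerns correlations at a fixed scale in infinite volume. For an operator $K$ on $L^2(\R^{3n})$, let $\dG(K)=\sum K_{i_1\dots i_n}$, summed over $n$-tuples of distinct particles. We say that $K$ is \emph{supported} in a compact set $U\subset\R^3$ if $K=\chi^{\otimes n}K\chi^{\otimes n}$ for every $\chi\in C_c^\infty$ that equals $1$ near $U$. It has \emph{order} $r\in\{0,1,2\}$ if it is bounded from $H^s$ to $H^{s-r}$ whenever $s,s-r\in\{-1,0,1\}$. The largest of these norms is denoted by $\|K\|_r$. A \emph{local observable} is a finite sum of such $\dG(K)$ and a constant. Smeared densities have order $0$ and smeared currents have order $1$.

A \emph{stationary sequence} is a sequence of $N$-particle density matrices $\Gamma_N$ that commute with $H$, with translations and with complex conjugation, and that satisfy $\Tr\Gamma_NH\le CN$. Gibbs states and normalized ground state projections are examples, by Lemma \ref{lem:trial}. The reduced density matrices are defined by $\Tr\gamma_N^{(n)}K=\la\dG(K)\ra_N:=\Tr\Gamma_N\dG(K)$. Consider the local bounds
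\begin{equation}\label{eq:D1}
\sup_N\Tr\big[(1-\Delta)\chi^{\otimes n}\gamma_N^{(n)}\chi^{\otimes n}\big]<\infty\qquad\text{for all $n$ and all }\chi\in C_c^\infty .
\end{equation}
Under \eqref{eq:D1}, a subsequence has weak-$*$ limits $\gamma^{(n)}$ that obey the same bounds. These define expectations $\la\cdot\ra$ for local observables of order at most $2$. By Rellich's theorem, $\la B\ra_N\to\la B\ra$ when $B$ has order at most $1$. We write $A\circ B=\frac12(AB+BA)$ and $\la A;B\ra=\la A\circ B\ra-\la A\ra\la B\ra$.

\begin{definition}[Debye screening]
A stationary sequence has \emph{Debye screening} if \eqref{eq:D1} holds and some subsequential limit has the following property. For all $n,n'$ there is a $p$ such that, for every $m$,
\begin{equation}\label{eq:D2}
|\la\dG(K);\dG(K')\ra|\le C_{n,n',m}\|K\|_r\|K'\|_{r'}\frac{(1+\diam U+\diam U')^p}{\dist(U,U')^m}.
\end{equation}
Here $K$ and $K'$ range over $n$- and $n'$-body operators supported in $U$ and $U'$, with $\dist(U,U')\ge1$ and $r+r'\le2$.
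\end{definition}

\begin{theorem}[Absence of Debye screening]\label{thm:nogo}
At any density and for any of the three statistics, no stationary sequence has Debye screening. In particular, this applies to Gibbs states at every temperature and to ground states.
\end{theorem}

\subsection{Summary of contributions}
The main new points, and the earlier ideas behind them, are as follows.
\begin{itemize}
\item The action $\cA$ is the transport cost of Benamou and Brenier \cite{BB} plus a Coulomb term. Loeper \cite{Loe} studied it, with both endpoints fixed, as a problem in cosmology. Hydrodynamic actions are known to govern large deviations of one-dimensional free fermions and related matrix integrals \cite{Aba,GZ}. Their appearance for the three-dimensional electron gas seems to be new.
\item For fermions the Feynman--Kac weights have signs, so restricting the paths gives no lower bound. We rule out cancellations by applying the frequency method of Agmon and Nirenberg \cite{AN} to Serfaty's modulated energy \cite{Ser}. A quantum modulated energy was used in real time by Golse and Paul \cite{GP}.
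\item It is known that fast clustering forces multipole sum rules \cite{BGLM,MG,Mar}, and Lemma \ref{lem:multi} is a version of this fact. Sum rules for the dipole and the current of the quantum jellium appear in \cite{MO}. We show that the sum rules contradict the commutation relations of the currents. This argument does not use thermal equilibrium.
\end{itemize}
We also record what is not proved. For fermions, the lower bound remains open at profiles that cannot be approximated from $\cR$. Theorem \ref{thm:main} concerns the macroscopic scale, so it complements the process-level result of \cite{HJJ} and does not contain it. Theorem \ref{thm:tail} is about a macroscopic bias, not about the two-point function. Theorem \ref{thm:nogo} says that \eqref{eq:D1} and \eqref{eq:D2} cannot both hold. It does not establish \eqref{eq:D1}, and it does not say which correlation function decays slowly.

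\section{Top-level proof of the main result}\label{sec:top}

Through Section \ref{sec:inst} we use the coordinates $y_i=x_i/L\in\T$. For $u,m\in C^6([0,\tau]\times\T)$ with $u_0=0$ and $\int m_t=1$, where $m$ may change sign, put
\[
R_t=\partial_tu+\tfrac12|\nabla u|^2-\om^2G*m_t,\qquad
\mathcal D(u,m)=2\int_0^\tau\big(\max_\T R_t+\om^2\cE(m_t)\big)\dd t .
\]

\begin{proposition}[Upper bound]\label{prop:up}
For all statistics, $\Lambda_N(2u_\tau)\le\mathcal D(u,m)+O(N^{-2/3}\log N)$.
\end{proposition}

\begin{lemma}[Duality]\label{lem:dual}
For smooth $\vp$, we have $\inf\{\mathcal D(u,m):2u_\tau=\vp\}\le\Lambda(\vp)$.
\end{lemma}

\begin{proposition}[Lower bound without signs]\label{prop:bose}
Part {\rm(2)} of Theorem \ref{thm:main} holds.
\end{proposition}

\begin{proposition}[Lower bound along an instanton]\label{prop:fermi}
For all statistics and every instanton $(u,\mu)$, we have $\Lambda_N(2u_\tau)\ge\mathcal D(u,\mu)-O(N^{-2/3}\log N)$.
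\end{proposition}

\begin{proposition}[Existence of instantons]\label{prop:exist}\mbox{}
\begin{enumerate}
\item The set $\cR$ contains all probability densities in an $H^{12}$-neighborhood of $1$.
\item For smooth $\vp$ and small $|\e|$, there is an instanton with $2\nabla u_\tau=\e\nabla\vp$. It is of class $C^9$ in $(\e,t,y)$, and it equals $(0,1)$ at $\e=0$.
\item Every smooth positive probability density $\nu(y_1)$ is the endpoint of an instanton with action $2\om\tanh(\om\tau)\cE(\nu)$.
\end{enumerate}
\end{proposition}

We first explain how these statements give the LDP.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:up} and Lemma \ref{lem:dual}, $\limsup\Lambda_N(\vp)\le\Lambda(\vp)$ for smooth $\vp$. Since $I$ is convex and lower semicontinuous, $I(\nu)=\sup_\vp(\int\vp\,\dd\nu-\Lambda(\vp))$, with the supremum over smooth $\vp$. As $\cP$ is compact, Chebyshev's inequality and a finite covering give (1). Part (2) is Proposition \ref{prop:bose}.

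Let $(u,\mu)$ be an instanton and $\vp=2u_\tau$. For any path $(\nu,v)$ we have $\int u_\tau\dd\nu_\tau=\iint(\partial_tu+v\cdot\nabla u)\dd\nu_t\dd t$. Inserting \eqref{eq:EP} and completing the squares,
\begin{equation}\label{eq:verif}
\int\vp\,\dd\nu_\tau-\cA(\nu,v)=\mathcal D(u,\mu)-\int_0^\tau\Big(\int|v-\nabla u|^2\dd\nu_t+2\om^2\cE(\nu_t-\mu_t)\Big)\dd t .
\end{equation}
Hence $\Lambda(\vp)=\mathcal D(u,\mu)$, the only maximizer in the definition of $\Lambda(\vp)$ is $\mu_\tau$, and $I(\mu_\tau)=\cA(\mu,\nabla u)$. Propositions \ref{prop:up} and \ref{prop:fermi} now give (4).

By (1) and (4), the measures $\P_N^\vp$ obey the large deviation upper bound with rate function $I(\nu)-\int\vp\,\dd\nu+\Lambda(\vp)$. This vanishes only at $\mu_\tau$. Therefore
\begin{equation}\label{eq:conc}
\P_N^\vp(\mu_N\in O)\to1\qquad\text{for every neighborhood $O$ of }\mu_\tau .
\end{equation}
Moreover,
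\[
\P_N(\mu_N\in O)\ge\P_N^\vp(\mu_N\in O)\exp\Big(a_N\Lambda_N(\vp)-a_N\sup_{\nu\in O}\int\vp\,\dd\nu\Big).
\]
Letting $N\to\infty$ and then shrinking $O$ gives the lower bound at $\mu_\tau$. Together with Proposition \ref{prop:exist}, this proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:planar}]
The function $I$ is convex, lower semicontinuous and translation invariant, so averaging over translations does not increase it. Among measures with a given first marginal, it is therefore smallest at the planar one. For the same reason, the heat kernel mollifications $\nu_s$ of a planar $\nu$ satisfy $I(\nu_s)\to I(\nu)$ as $s\to0$. By Proposition \ref{prop:exist}(3) and \eqref{eq:verif}, we have $\nu_s\in\cR$ and $I(\nu_s)=2\om\tanh(\om\tau)\cE(\nu_s)$. The upper and lower bounds now follow from Theorem \ref{thm:main}.
\end{proof}

\section{Energy estimates and the upper bound}\label{sec:energy}

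\subsection{Modulated energy}
For bounded $m$ with $\int m=1$ and distinct points $y_1,\dots,y_N$, put $\nu=\mu_N-m$ and
\[
F(m)=\frac12\iint_{y\ne y'}G(y-y')\,\dd\nu(y)\,\dd\nu(y').
\]
With $T=-(2L^2)^{-1}\sum_i\Delta_{y_i}$, we have
\begin{equation}\label{eq:split}
H=T+a_N\om^2F(1),\qquad F(1)=F(m)+\int G*m\,\dd\mu_N-\cE(m).
\end{equation}
The next lemma is a version of the commutator estimate of \cite{Ser}. For smooth vector fields it has a short proof.

\begin{lemma}[Commutator estimate]\label{lem:comm}
There is a $C_0$, depending only on $\|m\|_\infty$, such that $F(m)+C_0N^{-2/3}\ge0$ and, for every vector field $v\in C^5$,
\[
\Big|\iint_{y\ne y'}\big(v(y)-v(y')\big)\cdot\nabla G(y-y')\,\dd\nu\,\dd\nu\Big|\le C\|v\|_{C^5}\big(F(m)+C_0N^{-2/3}\big).
\]
\end{lemma}

\begin{proof}
For $0<r\le2$, write $G=G_r+W_r-r^2$. Here $W_r\ge0$ is the periodization of $e^{-|y|/r}/(4\pi|y|)$, and $G_r$ has Fourier coefficients $g_r(k)=|k|^{-2}(1+r^2|k|^2)^{-1}$ for $k\ne0$. Put
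\[
Q_r=\sum_{k\ne0}g_r(k)|\hat\nu(k)|^2,\qquad P_r=N^{-2}\sum_{i\ne j}W_r(y_i-y_j).
\]
Since $G_r(0)\le C/r$ and $\int W_r=r^2$,
\[
2F(m)=Q_r+P_r+O\big((Nr)^{-1}+r^2\big).
\]
Take $r=N^{-1/3}$ and apply this with both $r$ and $2r$. This gives the first claim, and it bounds $Q_r$ and $P_{2r}$ by $2(F(m)+C_0N^{-2/3})$.

We have $|(v(y)-v(y'))\cdot\nabla W_r(y-y')|\le C\|\nabla v\|_\infty W_{2r}(y-y')$. So $W_r$ contributes at most $C\|\nabla v\|_\infty(P_{2r}+r^2)$ to the double integral.

The kernel produced by $G_r$ is continuous and vanishes on the diagonal. After mollifying $\nu$, its contribution is bounded by
\[
\sum_{k,l\ne0}|\hat v(k-l)|\,|kg_r(k)-lg_r(l)|\,|\hat\nu(k)|\,|\hat\nu(l)| .
\]
We claim that $|kg_r(k)-lg_r(l)|\le C(1+|k-l|)^3\sqrt{g_r(k)g_r(l)}$. If $|k-l|\le|k|/2$, this follows from the mean value theorem, as $|\nabla(kg_r(k))|\le Cg_r(k)$. Otherwise $|k|,|l|\le3|k-l|$, and we use $g_r(k)/g_r(l)\le\max(1,|l|/|k|)^4$ and the same bound with $k$ and $l$ exchanged. By Young's inequality, the sum is at most $C\|v\|_{C^5}Q_r$.
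\end{proof}

Since $a_NN^{-2/3}$ is of order $N$, the lemma gives $H\ge T-CN$.

\begin{lemma}[Trial states and partition function]\label{lem:trial}
For each positive probability density $m\in C^6$, there is a normalized $\psi\in H^2$ with the required symmetry such that $(\psi,(T+a_N\om^2F(m))\psi)\le CN$. Moreover,
\[
e^{-CN}\le Z\le e^{CN\log N},\qquad\Tr e^{-2H/L^2}\le e^{CN\log N},\qquad Z^{-1}\Tr He^{-\beta H}\le CN .
\]
\end{lemma}

\begin{proof}
For Bose and Boltzmann statistics, take $\psi=(\sqrt m)^{\otimes N}$. The expectation of $F(m)$ is then $-\cE(m)/N\le0$.

For fermions, let $\chi$ be a diffeomorphism of $\T$ with Jacobian $m$ \cite{Mos}. Take the Slater determinant of the orthonormal functions $\sqrt m\,e^{ik\cdot\chi}$, for the $N$ smallest $k\in2\pi\Z^3$, with all spins equal. Its kinetic energy is at most $CN^{5/3}/L^2\le CN$. Its density is $Nm$, so the direct terms in $F(m)$ cancel. The expectation of $F(m)$ is thus $-\frac1{2N^2}\iint G|\gamma|^2$, where $\gamma$ is the projection onto the orbitals. This is at most $C/N$, because $G$ is bounded below.

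Taking $m=1$ gives $Z\ge e^{-CN}$. The two upper bounds on traces follow from $H\ge T-CN$.

By convexity of $\log Z$, the mean energy is at most $\frac2\beta\log(Z(\beta/2)/Z(\beta))$. For fermions and bosons, $\Tr e^{-\beta T/2}\le e^{CN}$ by comparison with the ideal grand canonical gas. For Boltzmann statistics, $Z(\beta/2)\le(CL^3)^N$. In this case the Peierls--Bogoliubov inequality and $\int G=0$ also give $Z(\beta)\ge\Tr e^{-\beta T}\ge(L^3/C)^N$. The last bound follows in all cases.
\end{proof}

\subsection{The weighted semigroup}
Let $u,m$ be as in Section \ref{sec:top}. Put $U_t=L^2\sum_iu_t(y_i)$ and
\[
S_t=T+a_N\om^2F(m_t),\qquad A_t=\sum_i\big(\nabla u_t(y_i)\cdot\nabla_i+\tfrac12\Delta u_t(y_i)\big).
\]
The operator $A_t$ is antisymmetric, and $e^{U_t}Te^{-U_t}=T+A_t-\frac{a_N}2\int|\nabla u_t|^2\dd\mu_N$. By \eqref{eq:split}, the vector $\Psi_t=e^{U_t}e^{-tH}\psi$ therefore solves
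\begin{equation}\label{eq:evol}
\partial_t\Psi_t=-(S_t+A_t)\Psi_t+a_N\Big(\int R_t\,\dd\mu_N+\om^2\cE(m_t)\Big)\Psi_t .
\end{equation}
The Laplace functional is a Hilbert--Schmidt norm:
\begin{equation}\label{eq:HS}
e^{a_N\Lambda_N(2u_\tau)}=Z^{-1}\|e^{U_\tau}e^{-\tau H}\|_{\rm HS}^2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:up}]
Let $\delta=L^{-2}$, so that $a_N\delta=N$. Since $S_t\ge-CN$, integrating \eqref{eq:evol} from $\delta$ to $\tau$ gives
\[
\|e^{U_\tau}e^{-(\tau-\delta)H}e^{-U_\delta}\|^2\le e^{a_N\mathcal D(u,m)+CN}.
\]
Because $u_0=0$, we have $\|e^{U_\delta}\|\le e^{CN}$. Now bound the Hilbert--Schmidt norm in \eqref{eq:HS} by $\|e^{U_\tau}e^{-(\tau-\delta)H}\|\,\|e^{-\delta H}\|_{\rm HS}$, and apply Lemma \ref{lem:trial}.
\end{proof}

\section{Lower bounds}\label{sec:low}

\subsection{Bose and Boltzmann statistics}

\begin{proof}[Proof of Proposition \ref{prop:bose}]
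Let $(\mu,v)$ be a path of finite action with $\mu_\tau\in O$. Convolve $\mu$ and $\mu v$ with a heat kernel of small variance. This keeps the endpoint in $O$ and does not increase the action. So we may assume that $\mu_t$ is smooth and positive, uniformly in $t$, and that $v\in L^2([0,\tau];C^2)$.

Let $\mathbb W$ be the law of $N$ independent Brownian motions on $\T$ with generator $\Delta/(2L^2)$ and uniform starting points. Let $\mathbb Q$ be the law of $N$ independent diffusions with the same noise, initial law $\mu_0$ and drift $v_t+\nabla\log\mu_t/(2L^2)$. Under $\mathbb Q$, each particle has law $\mu_t$ at time $t$. Put
\[
\Xi=\log\frac{\dd\mathbb Q}{\dd\mathbb W}+a_N\om^2\int_0^\tau F(1)\,\dd t .
\]
By Girsanov's theorem, $\E_{\mathbb Q}\Xi\le\frac12a_N\cA(\mu,v)+CN$. The negative part of $\Xi$ has $\mathbb Q$-expectation at most $CN$, by Lemma \ref{lem:comm}.

Let $B$ be the event that the empirical measure at time $\tau$ lies in $O$. By the law of large numbers, $\mathbb Q(B)\to1$. The Feynman--Kac formula and Jensen's inequality give
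\[
(\mathbf 1_{\{\mu_N\in O\}},e^{-\tau H}1)\ge\E_{\mathbb Q}[\mathbf 1_Be^{-\Xi}]\ge\mathbb Q(B)\exp\Big(-\frac{\E_{\mathbb Q}\Xi+CN}{\mathbb Q(B)}\Big).
\]
The constant function $1$ is a symmetric unit vector. Hence $Z\,\P_N(\mu_N\in O)=\|\mathbf 1_{\{\mu_N\in O\}}e^{-\tau H}\|_{\rm HS}^2$ is at least the square of the left-hand side. Since $\log Z=o(a_N)$, the claim follows.
\end{proof}

\subsection{Fermi statistics}
The following argument uses no positivity of the heat kernel, and it applies to every statistics.

\begin{proof}[Proof of Proposition \ref{prop:fermi}]
Take $m=\mu$, so that $R_t=0$, and put $v=\nabla u$. Let $\psi$ be the trial state of Lemma \ref{lem:trial} for $\mu_0$, and set
\[
\Phi_t=\exp\Big(-a_N\om^2\int_0^t\cE(\mu_s)\dd s\Big)\Psi_t .
\]
This vector never vanishes. As a function of $t$ with values in $H^2$, it is continuous on $[0,\tau]$ and $C^1$ on $(0,\tau]$. By \eqref{eq:evol}, it solves $\partial_t\Phi=-(S_t+A_t)\Phi$.

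Consider the frequency $D(t)=(\Phi,S_t\Phi)/\|\Phi\|^2$. Then $\partial_t\log\|\Phi\|^2=-2D$, and
\[
D'=\frac{(\Phi,\dot S_t\Phi)-2\operatorname{Re}(S_t\Phi,A_t\Phi)}{\|\Phi\|^2}-2\Big(\frac{\|S_t\Phi\|^2}{\|\Phi\|^2}-D^2\Big).
\]
The last bracket is nonnegative, so we may drop it for an upper bound.

For the first term we integrate by parts, first for smooth $\Phi$ and then by continuity in $H^2$. The kinetic energy contributes
\[
-2\operatorname{Re}(T\Phi,A_t\Phi)=-\frac1{L^2}\sum_i\Big((\nabla_i\Phi,\nabla^2u(y_i)\nabla_i\Phi)-\tfrac14(\Phi,\Delta^2u(y_i)\Phi)\Big).
\]
This is at most $C(\Phi,(T+N)\Phi)$. The potential energy contributes $a_N\om^2$ times the expectation of
\[
\partial_tF(\mu_t)+\sum_iv(y_i)\cdot\nabla_iF(\mu_t)=\frac12\iint_{y\ne y'}\big(v(y)-v(y')\big)\cdot\nabla G(y-y')\,\dd\nu\,\dd\nu,
\]
where $\nu=\mu_N-\mu_t$ and we used the continuity equation.

Both $T$ and $F(\mu_t)+C_0N^{-2/3}$ are nonnegative. Lemma \ref{lem:comm} therefore gives $D'\le C(D+C'N)$. Since $D(0)\le CN$, Gronwall's lemma yields $D\le CN$ on $[0,\tau]$. Hence $\|\Phi_\tau\|^2\ge e^{-CN}$, that is,
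\[
\|e^{U_\tau}e^{-\tau H}\psi\|^2\ge e^{a_N\mathcal D(u,\mu)-CN}.
\]
We conclude by \eqref{eq:HS} and Lemma \ref{lem:trial}.
\end{proof}

\section{Instantons}\label{sec:inst}

\subsection{Construction}
We use Lagrangian coordinates, following Ebin and Marsden \cite{EM}. For a diffeomorphism $X$ of $\T$, let $\mu_X$ be the image of Lebesgue measure under $X$, and put $E(X)=(\nabla G*\mu_X)\circ X$. Suppose that
\begin{equation}\label{eq:newton}
\ddot X_t=\om^2E(X_t),\qquad\dot X_0=0 .
\end{equation}
Set $\mu_t=\mu_{X_t}$, and define $u$ by
\[
u_t\circ X_t=\int_0^t\Big(\tfrac12|\dot X_s|^2+\om^2(G*\mu_s)\circ X_s\Big)\dd s .
\]
The vector fields $(\nabla X_t)^{\mathsf T}\dot X_t$ and $\nabla(u_t\circ X_t)$ vanish at $t=0$ and have the same time derivative. Hence $\dot X_t=\nabla u_t\circ X_t$, and $(u,\mu)$ solves \eqref{eq:EP}.

\begin{proof}[Proof of Proposition \ref{prop:exist}]
Let $X-\mathrm{id}$ be small in $H^{12}$, and put $M=\nabla X$ and $J=\det M$. We have $\Delta\nabla G*\mu=-\nabla\mu$ and $\mu_X\circ X=1/J$. Changing variables, $E=E(X)$ solves
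\[
\dv\big(JM^{-1}M^{-\mathsf T}\nabla E\big)=-JM^{-\mathsf T}\nabla(1/J),\qquad\int E=0,
\]
where the equation holds componentwise.

The coefficients are analytic functions of $M$ in the Banach algebra $H^{11}$. The operator on the left is close to $\Delta$, so it is invertible from mean-zero $H^{12}$ to mean-zero $H^{10}$. Thus $X\mapsto E(X)\in H^{12}$ is analytic near the identity. Its derivative at the identity is the projection $\Pi=\nabla\Delta^{-1}\dv$ onto gradients.

Consequently \eqref{eq:newton} is an ordinary differential equation in $H^{12}$. For $X_0=\mathrm{id}+\xi$ with $\xi$ small, it has a solution on $[0,\tau]$ that is smooth in $(\xi,t)$. Its linearization in $\xi$ is $(1-\Pi)\xi+\cosh(\om t)\Pi\xi$. Since $H^{12}\subset C^{10}$, the pair $(u,\mu)$ is of class $C^9$, jointly with any smooth parameter.

(1) The linearization at $t=\tau$ is invertible, so $X_\tau$ covers a neighborhood of the identity. Moser's construction \cite{Mos} writes every probability density near $1$ in $H^{12}$ as $\mu_X$, with $X$ in this neighborhood.

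(2) Consider the equation
\[
\dot X_\tau-\tfrac\e2\nabla\vp\circ X_\tau+(1-\Pi)\xi=0 .
\]
Its derivative in $\xi$ at $(\xi,\e)=(0,0)$ is $\om\sinh(\om\tau)\Pi+(1-\Pi)$, which is invertible. So there is a smooth solution $\xi(\e)$ with $\xi(0)=0$.

The field $w=(1-\Pi)\xi$ is divergence free, and it equals $\nabla(\frac\e2\vp-u_\tau)\circ X_\tau$. Hence $(\nabla X_\tau)^{\mathsf T}w$ is a gradient, and $\int w\cdot(\nabla X_\tau)^{\mathsf T}w=0$. Since $\nabla X_\tau$ is close to the identity, $w=0$. Thus $2\nabla u_\tau=\e\nabla\vp$.

(3) Let $y_1\mapsto y_1+\xi(y_1)$ be an increasing map of the circle that sends Lebesgue measure to $\nu$. By rotating the variable, we can arrange that $\int\xi=0$. For any such planar map $X$, Gauss's law gives $E(X)=\xi e_1$ and $2\cE(\mu_X)=\int\xi^2$. So
\[
X_t=\mathrm{id}+\frac{\cosh\om t}{\cosh\om\tau}\,\xi e_1
\]
is a family of diffeomorphisms that solves \eqref{eq:newton}. Its action is $\om\tanh(\om\tau)\int\xi^2$.
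\end{proof}

\subsection{The density outside the bias}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Take the instanton of Proposition \ref{prop:exist}(2). Adding a constant to the bias does not change the tilted law, so \eqref{eq:conc} gives the convergence, with $\mu^\e=\mu_\tau$. It remains to expand in $\e$. Superscripts denote Taylor coefficients.

Put $V=G*\mu$, so that $\mu=1-\Delta V$. Up to functions of $t$ alone, \eqref{eq:EP} reads
\[
\partial_tu=\om^2V-\tfrac12|\nabla u|^2,\qquad\partial_tV=u+G*\dv(\Delta V\,\nabla u),
\]
with $u_0=0$ and $u_\tau=\e\vp/2$. At first order,
\[
u^{(1)}=\alpha(t)\vp,\qquad V^{(1)}=\alpha'(t)\vp/\om^2,\qquad\alpha(t)=\frac{\sinh\om t}{2\sinh\om\tau}.
\]
At second order, $(\partial_t^2-\om^2)u^{(2)}=\alpha\alpha'(h-|\nabla\vp|^2)$, with zero boundary values. Hence
\[
u^{(2)}=b(t)\big(h-|\nabla\vp|^2\big),\qquad b(t)=\frac{\sinh\om t\,(\cosh\om t-\cosh\om\tau)}{12\,\om\sinh^2\om\tau}.
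\]

Now work in the open set $\T\setminus\supp\vp$, where $h$ is harmonic. The functions $n=\mu-1$ and $\theta=\Delta u$ satisfy the local equations
\[
\partial_t\theta+\tfrac12\Delta|\nabla u|^2=-\om^2n,\qquad\partial_tn+\theta+\dv(n\nabla u)=0,\qquad\theta_0=\theta_\tau=0 .
\]
In this set, $n^{(1)}$ and $\nabla u^{(1)}$ vanish. So the nonlinear terms vanish at orders two and three, and the boundary conditions force $n^{(2)}=n^{(3)}=0$.

At order four, the only source is $\frac12\Delta|b\nabla h|^2=b^2|\nabla^2h|^2$. Therefore
\[
(\partial_t^2-\om^2)n^{(4)}=b^2|\nabla^2h|^2,\qquad\partial_tn^{(4)}=0\ \text{ at }t=0\text{ and }t=\tau .
\]
Multiplying by $\cosh\om t$ and integrating over $[0,\tau]$, we obtain
\[
-\om\sinh(\om\tau)\,n^{(4)}_\tau=|\nabla^2h|^2\int_0^\tau b(t)^2\cosh\om t\,\dd t .
\]
This is the stated formula.
\end{proof}

\section{Absence of clustering}\label{sec:clust}

We return to the coordinates $x_i$ and prove Theorem \ref{thm:nogo} by contradiction. Throughout this section, $\la\cdot\ra$ is a limit of a stationary sequence that satisfies \eqref{eq:D1} and \eqref{eq:D2}. It is translation invariant and has density $\rho$. It vanishes on self-adjoint observables that change sign under complex conjugation. A function is called \emph{rapidly decreasing} if it decays faster than every power.

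\subsection{Local observables}
For $f\in C_c^\infty$, put
\[
q(f)=\sum_if(x_i),\qquad J(f)=i[T,q(f)]=\sum_i\nabla f(x_i)\circ p_i,
\]
where $p=-i\nabla$. Then $\la J(f)\ra=0$ and $i[q(f),J(f')]=-q(\nabla f\cdot\nabla f')$. Fix a smooth radial probability density $\eta$ supported in $\{|x|\le1/2\}$, and put $q_z=q(\eta(\cdot-z))$.

Orders add under products, as long as the sum is at most $2$, and norms multiply up to constants. Observables with disjoint supports commute. We need three further facts.

\smallskip\noindent\emph{Cumulants.}
Let $\tilde A=A-\la A\ra$ and $\kappa(A,B,C)=\la\tilde A\circ(\tilde B\circ\tilde C)\ra$. Suppose that $A,B,C$ have total order at most $2$ and are supported in balls of a fixed radius, whose centers form a set of diameter $D$. Then $|\kappa|$ is at most $C_m(1+D)^{-m}$ times the product of the norms, for every $m$. Indeed, one center is at distance at least $D/2$ from the other two. For large $D$, the cumulant is thus the covariance of that observable with the product of the other two, and \eqref{eq:D2} applies.

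\smallskip\noindent\emph{Polynomials.}
For a harmonic polynomial $Y$, let $Y_R=\eta*(\chi_RY)$, where $\chi_R=\chi(\cdot/R)$ and $\chi\in C_c^\infty$ equals $1$ on the unit ball. Then $Y_R=Y$ on $\{|x|\le R-1\}$. Decompose $Y_R$ with a partition of unity at unit scale. This shows that covariances and cumulants containing at least one fixed local observable converge absolutely as $R\to\infty$, in each of the other slots. We write $q(Y)$ and $J(Y)$ in the limits.

\smallskip\noindent\emph{Approximation.}
Let $\cS$ be the algebra generated by the $q(f)$ and by the $\dG(K)$ with $K$ a one-body operator whose kernel is in $C_c^\infty$. Let $P_\e=\chi\Pi_\e\chi$. Here $\chi$ is a real cutoff, equal to $1$ near the relevant support, and $\Pi_\e$ projects onto the Fourier modes $|k|\le1/\e$ of a cube containing $\supp\chi$. The $P_\e$ are real and self-adjoint. They are uniformly bounded and strongly convergent on $L^2$ and $H^{\pm1}$.

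Given $B$ of order at most $1$, replace each of its kernels $K$ by $P_\e^{\otimes n}KP_\e^{\otimes n}$. This gives $B_\e\in\cS$, with a common support and bounded norms. For every $A$ of order at most $1$, we have $\la AB_\e\ra\to\la AB\ra$ and $\la B_\e A\ra\to\la BA\ra$. By \eqref{eq:D2} and dominated convergence, covariances with $q(Y)$ and $J(Y)$ converge as well.

\subsection{The stationary hierarchy}
Let $g(x)=1/(4\pi|x|)$ and $g_s=g-g*\eta*\eta$. By Newton's theorem, $g_s$ is nonnegative and supported in the unit ball. For $B\in\cS$, define
\[
\cL B=i\Big[T+\sum_{i<j}g_s(x_i-x_j),B\Big],\qquad\delta_yB=i[q_y,B],
\]
\[
c_B(z)=\la q_z;B\ra,\qquad\psi_B=g*c_B .
\]
By Hardy's inequality, $\cL B$ is a local observable of order at most $1$. The observable $\delta_yB$ lies in $\cS$ and vanishes for large $|y|$. Moreover $\int\delta_yB\,\dd y=0$, because $B$ conserves the particle number. The function $c_B$ is rapidly decreasing.

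\begin{lemma}[Hierarchy]\label{lem:bbgky}
For every $B\in\cS$, we have $\la\cL B\ra+\int\psi_{\delta_yB}(y)\,\dd y=0$.
\end{lemma}

\begin{proof}
On the torus of side $L$, let $\Phi$ be the mean-zero solution of $-\Delta\Phi(y)=q_y-\rho$. Up to a constant of order $N$,
\[
H=T+\sum_{i<j}g_s(x_i-x_j)+\frac12\int|\nabla\Phi|^2,
\]
with $g_s$ periodized. All three terms are nonnegative. The energy bound and translation invariance therefore give $\la|\nabla\Phi(y)|^2\ra_N\le C$. Also $\la\nabla\Phi(y)\ra_N=0$.

The state $\Gamma_N$ is a mixture of eigenfunctions of $H$, and $B$ preserves $H^2$. So $\la i[H,B]\ra_N=0$, which reads
\begin{equation}\label{eq:stat}
\la\cL B\ra_N+\int\big\la(\Phi(y)-\Phi(0))\circ\delta_yB\big\ra_N\,\dd y=0 .
\end{equation}

For $A\in\cS$, let $f_N(y)=\la(\Phi(y)-\Phi(0))\circ A\ra_N$. By Cauchy--Schwarz and \eqref{eq:D1}, these functions are uniformly Lipschitz. Any limit $f$ solves $-\Delta f=c_A$. By Liouville's theorem, $f(y)=\psi_A(y)-\psi_A(0)+v\cdot y$ for some vector $v$.

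The average of $\nabla f_N$ over a ball of radius $r$ equals $\la\nabla\Phi(0)\circ\bar A\ra_N$, where $\bar A$ is the corresponding average of centered translates of $A$. By \eqref{eq:D2}, $\lim_N\la\bar A^*\circ\bar A\ra_N$ tends to $0$ as $r\to\infty$. Since $\nabla\psi_A$ vanishes at infinity, it follows that $v=0$.

We can now pass to the limit in \eqref{eq:stat} by dominated convergence. The term $\int\psi_{\delta_yB}(0)\,\dd y$ vanishes, because $\int\delta_yB\,\dd y=0$.
\end{proof}

Apply the lemma to $A\circ B$, and subtract $\la A\ra$ times the identity for $B$ and $\la B\ra$ times the identity for $A$. With $d_B(y)=\la\delta_yB\ra$, we obtain
\begin{multline}\label{eq:star}
\la\cL A;B\ra+\la A;\cL B\ra+\int(d_B\psi_A+d_A\psi_B)\,\dd y\\
+\iint g(y-z)\big[\kappa(q_z,A,\delta_yB)+\kappa(q_z,\delta_yA,B)\big]\dd y\,\dd z=0 .
\end{multline}

\subsection{Sum rules}

\begin{lemma}[Multipole sum rule]\label{lem:multi}
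For every harmonic polynomial $Y$ and every local $B$ of order at most $1$, we have $\la q(Y);B\ra=0$.
\end{lemma}

\begin{proof}
By approximation, we may take $B\in\cS$. Fix a real $f\in C_c^\infty$ with $\int f\ne0$, and let $A\in\cS$ be an approximant of the current $\dG(f\circ p^1)$ in the first direction. It is self-adjoint and changes sign under conjugation, so $c_A=0$. We have $\int d_A=0$. The dipole moment $v=\int y\,d_A(y)\,\dd y$ tends to $-\rho(\int f)e_1$ along the approximation, so we may assume that $v\ne0$.

In \eqref{eq:star}, replace $A$ by its translate by $x$. The two covariances and the double integral are rapidly decreasing in $x$. Hence so is
\[
w(x)=\int d_A(y-x)\psi_B(y)\,\dd y .
\]
The function $-\Delta w(x)=\int d_A(y-x)c_B(y)\,\dd y$ is rapidly decreasing too. For every harmonic polynomial $Y'$, it follows that
\[
0=-\int Y'\Delta w=\int(d_A*Y')\,c_B=\la q(d_A*Y');B\ra .
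\]

It remains to show that every harmonic polynomial $Y$ has the form $d_A*Y'$. We have $d_A*Y'=-v\cdot\nabla Y'$ plus higher derivatives of $Y'$. By induction on the degree, it suffices to solve $v\cdot\nabla Y'=Y$ with $Y'$ harmonic and $\deg Y'\le\deg Y+1$. In coordinates where $v$ points along the first axis, the Laplacian of $\int_0^{x_1}Y$ is a polynomial in $(x_2,x_3)$. We subtract a polynomial in $(x_2,x_3)$ with the same Laplacian.
\end{proof}

\begin{lemma}[Current sum rule]\label{lem:curr}
There is a real, even, rapidly decreasing function $s$ such that, for every harmonic polynomial $Y$ and every local $B$ of order at most $1$,
\[
\la J(Y);B\ra=-\la i[q(s*Y),B]\ra .
\]
\end{lemma}

\begin{proof}
Let $s=\psi_{q_0}$. The function $c_{q_0}$ is real and even, and by Lemma \ref{lem:multi} it is orthogonal to all harmonic polynomials. The Taylor polynomials of $z\mapsto g(x-z)$ at $z=0$ are harmonic. Hence $s$ is rapidly decreasing.

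By approximation, we may take $B\in\cS$. Use \eqref{eq:star} with $A=q(Y_R)$. Then $\cL A=J(Y_R)$, $\delta_yA=0$ and $\psi_A=s*(\chi_RY)$. Now let $R\to\infty$.

The term $\la A;\cL B\ra$ tends to $0$ by Lemma \ref{lem:multi}. Since $q_z$ commutes with $A$,
\[
\kappa(q_z,A,\delta_yB)=\la A;\tilde q_z\circ\widetilde{\delta_yB}\ra .
\]
This also tends to $0$ by Lemma \ref{lem:multi}. It is rapidly decreasing in $z$, uniformly in $R$, so the double integral tends to $0$. We are left with $\la J(Y);B\ra+\int d_B\,(s*Y)=0$. As $s*Y$ is harmonic, $\eta*s*Y=s*Y$, and the integral equals $\la i[q(s*Y),B]\ra$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nogo}}
Rotate the coordinates so that the matrix $\int x_ax_b\,s(x)\,\dd x$ is diagonal, and take
\[
Y=x_1x_2x_3,\qquad Y'=x_3 .
\]
Then $s*Y=s_0Y$ and $s*Y'=s_0Y'$, where $s_0=\int s$. Let $f\in C_c^\infty(\R^6)$ and $B=\dG(f)-\la\dG(f)\ra$. This observable commutes with all densities.

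Lemma \ref{lem:curr}, applied to $J(Y'_R)\circ B$, gives
\[
\kappa\big(J(Y),J(Y'_R),B\big)=s_0\la q(\nabla Y\cdot\nabla Y'_R);B\ra .
\]
The same identity holds with $Y$ and $Y'$ exchanged. As $R\to\infty$, both right-hand sides tend to $s_0\la q(x_1x_2);B\ra$. Therefore
\[
\kappa\big(J(Y),J(Y'),B\big)=\kappa\big(J(Y'),J(Y),B\big).
\]

For any operators, $A\circ(A'\circ B)-A'\circ(A\circ B)=\frac14[[A,A'],B]$. With $A=J(Y_R)$ and $A'=J(Y'_R)$ for large $R$, the double commutator equals $\sum_iw(x_i)\cdot\nabla_iB$, where $w(x)=(x_2,x_1,0)$. We conclude that
\[
\Big\la\sum_iw(x_i)\cdot\nabla_i\,\dG(f)\Big\ra=0\qquad\text{for all }f\in C_c^\infty(\R^6).
\]
So the pair density $\rho_2(x,x')$ is invariant under the volume-preserving linear flow generated by $w$.

This flow stretches the coordinate $x_1+x_2$ by $e^t$. Let $f_1,f_2\in C_c^\infty(\R^3)$ have supports that are separated by a plane on which $x_1+x_2$ is constant. Transporting both functions by the flow leaves $\la q(f_1);q(f_2)\ra$ unchanged. The distance between the supports grows at least like a multiple of $e^t$, while the diameters and the norms grow at most like $Ce^t$. Taking $m$ large in \eqref{eq:D2} and letting $t\to\infty$, we find $\la q(f_1);q(f_2)\ra=0$.

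The pair density is locally integrable, being the diagonal of a locally trace class operator. Hence $\rho_2=\rho^2$ almost everywhere, and
\[
\la q(f_1);q(f_2)\ra=\rho\int f_1f_2\qquad\text{for all }f_1,f_2\in C_c^\infty .
\]
In particular $\la q(1);q_0\ra=\rho\ne0$. This contradicts Lemma \ref{lem:multi}.\qed

\appendix
\section{Duality}\label{sec:dual}

\begin{proof}[Proof of Lemma \ref{lem:dual}]
Let $\mathcal M$ be the compact convex set of positive measures $\nu=\nu_t\,\dd t$ on $[0,\tau]\times\T$ whose time marginal is Lebesgue measure. Put
\[
\ell(\nu;u,m)=2\int R\,\dd\nu+2\om^2\int_0^\tau\cE(m_t)\,\dd t .
\]
This is affine and continuous in $\nu$, and convex in $(u,m)$. Its maximum over $\mathcal M$ is $\mathcal D(u,m)$. By the minimax theorem \cite{Fan}, there is a $\nu\in\mathcal M$ such that
\[
\inf_{u,m}\ell(\nu;u,m)=\inf_{u,m}\mathcal D(u,m),
\]
where $u_0=0$ and $2u_\tau=\vp$. Testing with Lebesgue measure shows that this value is at least $\int\vp$, so it is finite.

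The infimum over $m$ contributes $-2\om^2\int\cE(\nu_t)\,\dd t$. Next, replace $u$ by $u+\lambda f$, where $\lambda\in\R$ and $f$ vanishes at $t=0$ and $t=\tau$. Since the infimum is finite, we get $|\int\partial_tf\,\dd\nu|\le C\|\nabla f\|_{L^2(\nu)}$. By the Riesz representation theorem, there is a $v$ in the $L^2(\nu)$-closure of these gradients such that $\int(\partial_tf+v\cdot\nabla f)\,\dd\nu=0$ for all such $f$. Thus $(\nu,v)$ has a version that is a path \cite[Lemma 8.1.2]{AGS}.

For admissible $u$, it follows that
\[
\int(2\partial_tu+|\nabla u|^2)\,\dd\nu=\int\vp\,\dd\nu_\tau+\int\big(|\nabla u-v|^2-|v|^2\big)\dd\nu .
\]
Cutting off near $t=0$ and $t=\tau$ shows that $\nabla u$ lies in the same closure as $v$. So $\int|\nabla u-v|^2\dd\nu$ can be made arbitrarily small. We conclude that $\inf\mathcal D=\int\vp\,\dd\nu_\tau-\cA(\nu,v)\le\Lambda(\vp)$.
\end{proof}

\section{Notation guide}
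\begin{center}
\begin{tabular}{r|l|l}
Symbol&Meaning&Section\\\hline
$a_N,\ \om,\ \tau$&speed, plasma frequency, half the inverse temperature&\ref{sec:model}\\
$\cE,\ \cA,\ I$&Coulomb energy, action, rate function&\ref{sec:model}\\
$\Lambda_N,\ \Lambda$&logarithmic Laplace functionals&\ref{sec:model}\\
$\cR$&endpoints of instantons&\ref{sec:model}\\
$R_t,\ \mathcal D$&Hamilton--Jacobi residual, dual functional&\ref{sec:top}\\
$F(m)$&modulated energy&\ref{sec:energy}\\
$q(f),\ J(f),\ \kappa$&density, current, third cumulant&\ref{sec:clust}
\end{tabular}
\end{center}

\begin{thebibliography}{99}\small
\bibitem{Aba} A.~G. Abanov, \emph{Hydrodynamics of correlated systems}, in Applications of Random Matrices in Physics, Springer, 2006.
\bibitem{AN} S.~Agmon and L.~Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. \textbf{20} (1967).
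\bibitem{AM} A.~Alastuey and Ph.~A. Martin, \emph{Absence of exponential clustering in quantum Coulomb fluids}, Phys. Rev. A \textbf{40} (1989), 6485--6520.
\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{BB} J.-D. Benamou and Y.~Brenier, \emph{A computational fluid mechanics solution to the Monge--Kantorovich mass transfer problem}, Numer. Math. \textbf{84} (2000).
\bibitem{BGLM} L.~Blum, Ch.~Gruber, J.~L. Lebowitz and Ph.~A. Martin, \emph{Perfect screening for charged systems}, Phys. Rev. Lett. \textbf{48} (1982).
\bibitem{BF80} D.~C. Brydges and P.~Federbush, \emph{Debye screening}, Comm. Math. Phys. \textbf{73} (1980), 197--246.
\bibitem{BF81} D.~C. Brydges and P.~Federbush, \emph{Debye screening in classical Coulomb systems}, in Rigorous Atomic and Molecular Physics, Plenum, 1981, 371--439.
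\bibitem{BK} D.~C. Brydges and G.~Keller, \emph{Absence of Debye screening in the quantum Coulomb system}, J. Stat. Phys. \textbf{76} (1994), 285--297.
\bibitem{BM} D.~C. Brydges and Ph.~A. Martin, \emph{Coulomb systems at low density: a review}, J. Stat. Phys. \textbf{96} (1999), 1163--1330.
\bibitem{BS} D.~C. Brydges and E.~Seiler, \emph{Absence of screening in certain lattice gauge and plasma models}, J. Stat. Phys. \textbf{42} (1986), 405--424.
\bibitem{CGZ} D.~Chafa\"i, N.~Gozlan and P.-A. Zitt, \emph{First-order global asymptotics for confined particles with singular pair repulsion}, Ann. Appl. Probab. \textbf{24} (2014).
\bibitem{EM} D.~G. Ebin and J.~Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970).
\bibitem{Fan} K.~Fan, \emph{Minimax theorems}, Proc. Nat. Acad. Sci. USA \textbf{39} (1953).
\bibitem{GP} F.~Golse and T.~Paul, \emph{Mean-field and classical limit for the $N$-body quantum dynamics with Coulomb interaction}, Comm. Pure Appl. Math. \textbf{75} (2022).
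\bibitem{GZ} A.~Guionnet and O.~Zeitouni, \emph{Large deviations asymptotics for spherical integrals}, J. Funct. Anal. \textbf{188} (2002).
\bibitem{HJJ} C.~Hirsch, S.~Jansen and P.~Jung, \emph{Large deviations in the quantum quasi-1D jellium}, Probab. Math. Phys. \textbf{3} (2022), 381--429.
\bibitem{JLM} B.~Jancovici, J.~L. Lebowitz and G.~Manificat, \emph{Large charge fluctuations in classical Coulomb systems}, J. Stat. Phys. \textbf{72} (1993).
\bibitem{LS} T.~Lebl\'e and S.~Serfaty, \emph{Large deviation principle for empirical fields of Log and Riesz gases}, Invent. Math. \textbf{210} (2017), 645--757.
\bibitem{LN} E.~H. Lieb and H.~Narnhofer, \emph{The thermodynamic limit for jellium}, J. Stat. Phys. \textbf{12} (1975).
\bibitem{Loe} G.~Loeper, \emph{The reconstruction problem for the Euler--Poisson system in cosmology}, Arch. Ration. Mech. Anal. \textbf{179} (2006).
\bibitem{Mar} Ph.~A. Martin, \emph{Sum rules in charged fluids}, Rev. Mod. Phys. \textbf{60} (1988), 1075.
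\bibitem{MG} Ph.~A. Martin and Ch.~Gruber, \emph{Screening in quantum charged systems}, Phys. Rev. A \textbf{30} (1984).
\bibitem{MO} Ph.~A. Martin and Ch.~Oguey, \emph{Dipole and current fluctuations in the quantum one-component plasma at equilibrium}, J. Phys. A \textbf{18} (1985).
\bibitem{Mos} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965).
\bibitem{Ser} S.~Serfaty, \emph{Mean field limit for Coulomb-type flows}, with an appendix with M.~Duerinckx, Duke Math. J. \textbf{169} (2020).
\bibitem{Wig} E.~Wigner, \emph{On the interaction of electrons in metals}, Phys. Rev. \textbf{46} (1934), 1002.
\end{thebibliography}
\end{document}
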